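# Planar graphs have oriented chromatic number at most 56 and 2-edge-coloured chromatic number at most 32

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raspaud and Sopena proved in 1994 that every oriented planar graph has a homomorphism to an oriented graph on 80 vertices. Alon and Marshall proved the same bound for 2-edge-coloured planar graphs in 1998. These have remained the best known upper bounds. We lower them to 56 and 32 respectively, with explicit targets. It follows that planar graphs have pushable chromatic number at most 28 and signed chromatic number at most 16, where the previous bound in both cases was 40. The proofs use no acyclic colourings. We encode the types of edges as Hamming distances, and realise these distances by packing $T$-joins.

## 1. Introduction

Graphs are finite and simple unless called multigraphs. An *$(n,m)$-graph* is a graph in which each adjacency is either an arc of one of $n$ colours or an edge of one of $m$ colours. A *homomorphism* is a vertex map that preserves adjacencies, together with their colours and directions. The chromatic number $\chi_{n,m}(G)$ is the least order of an $(n,m)$-graph to which $G$ has a homomorphism. Let $\chi_{n,m}(\mathcal P)$ be its maximum over planar $(n,m)$-graphs.

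The Four Colour Theorem says that $\chi_{0,1}(\mathcal P)=4$. The next two cases are the *oriented graphs*, with $(n,m)=(1,0)$, and the *2-edge-coloured graphs*, with $(n,m)=(0,2)$. Finding the analogue of the Four Colour Theorem in these two cases is a central problem of the area.

### Previous results

Raspaud and Sopena [19] proved $\chi_{1,0}(\mathcal P)\le 80$, and Alon and Marshall [1] proved $\chi_{0,2}(\mathcal P)\le 80$. Both proofs use Borodin's acyclic 5-colour theorem [4]. So does their common generalisation
$$\chi_{n,m}(\mathcal P)\le 5(2n+m)^4,$$
due to Nešetřil and Raspaud [16]. Guśpiel and Gutowski [9] proved $\chi_{0,m}(\mathcal P)=\Theta(m^3)$, but their bound is better only for very large $m$. The best lower bounds in the two basic cases are $\chi_{1,0}(\mathcal P)\ge18$ (Marshall [11]) and $\chi_{0,2}(\mathcal P)\ge 20$ (Ochem, Pinlou and Sen [18]). See Clow [6] for a recent account of the oriented problem.

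Bandopadhyay, Sen and Taruni [2] determined the largest order of a planar $(n,m)$-clique. They present this as a step towards the chromatic problem, and remark that any improvement of the existing bounds on $\chi_{n,m}(\mathcal P)$ "seems like an extremely difficult problem".

### New results

We improve the upper bound in both basic cases.

**Theorem 1.** *There is an oriented graph on 56 vertices to which every oriented planar graph has a homomorphism. Hence $\chi_{1,0}(\mathcal P)\le56$.*

**Theorem 2.** *There is a 2-edge-coloured graph on 32 vertices to which every 2-edge-coloured planar graph has a homomorphism. Hence $\chi_{0,2}(\mathcal P)\le32$.*

For many planar graphs, 32 vertices also suffice in the oriented case.

**Theorem 3.** *There is an oriented graph on 32 vertices that receives a homomorphism from every oriented planar graph whose vertex set can be partitioned into two induced forests. In particular, oriented triangle-free planar graphs and oriented 2-outerplanar graphs have oriented chromatic number at most 32.*

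To *push* a vertex of an oriented graph is to reverse all arcs at that vertex. To *switch* a vertex of a 2-edge-coloured graph is to change the colour of every edge at that vertex. The *pushable chromatic number* is the least value of $\chi_{1,0}$ obtainable by pushing vertices. The *signed chromatic number*, in the homomorphism sense of [14], is the least value of $\chi_{0,2}$ obtainable by switching vertices.

**Corollary 4.** *Planar graphs have pushable chromatic number at most 28 and signed chromatic number at most 16.*

| Chromatic number | Class | Previous upper bound | New upper bound |
|---|---|---|---|
| oriented | planar | 80 [19] | **56** |
| 2-edge-coloured | planar | 80 [1] | **32** |
| pushable | planar | 40 [20] | **28** |
| signed | planar | 40 [18] | **16** |
| oriented | triangle-free planar | 40 [17] | **32** |
| oriented | 2-outerplanar | 40 [17] | **32** |
| 2-edge-coloured | triangle-free planar | 50 [18] | **32** |

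### Method

We label the vertices by binary words so that the Hamming distance across each edge has a prescribed value. Words of length six give Theorem 2.

Hamming distance is symmetric, so it cannot by itself record the direction of an arc. It can do so for the arcs of a cut, since the two sides supply a reference direction. For Theorem 1 we choose a cut such that every cycle within either side is a triangle. Words of length four then encode all arcs of the cut and, at the same time, properly 4-colour each side. Given this colouring, one or two further bits per vertex encode the remaining arcs.

## 2. Two known theorems

For a vertex set $U$ of a multigraph, let $\delta(U)$ be the set of edges with exactly one end in $U$. Let $T$ be a vertex set of even size. A *$T$-join* is an edge set whose odd-degree vertices are exactly those of $T$. A *$T$-cut* is a set $\delta(U)$ with $|U\cap T|$ odd.

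**Theorem A** (Guenin [8] for $k=4$; Dvořák, Kawarabayashi and Král' [7, Theorem 1] for $k=6$). *Let $k\in\{4,6\}$. Let $M$ be a plane multigraph and let $T\subseteq V(M)$ have even size. If the sizes of all $T$-cuts have the same parity and are at least $k$, then $M$ has $k$ pairwise disjoint $T$-joins.*

This result depends on the Four Colour Theorem. Guenin's manuscript, on which [7] also builds, is unpublished. Theorems 1 and 3 need only $k=4$, and only in the following dual form, for which Naserasr and Yu [15] have published an independent proof: if $B$ is a simple bipartite planar graph and $\Sigma\subseteq E(B)$, then there are four pairwise disjoint sets of the form $\Sigma\mathbin{\triangle}\delta(U)$.

A *triangle-forest* is a graph with no cycle of length greater than three. Equivalently, each of its blocks is a vertex, an edge or a triangle.

**Theorem B** (Thomassen [21]; see also Knauer, Rambaud and Ueckerdt [10, Theorem 1]). *The vertex set of every planar graph can be partitioned into two sets, each inducing a triangle-forest.*

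## 3. Prescribing Hamming distances

For $x,y\in\mathbb F_2^k$, let $\operatorname{dist}(x,y)$ be the number of coordinates in which they differ. A word is *even* or *odd* according to the parity of its number of ones. Write $\bar x$ for the word obtained by changing every coordinate of $x$. Then
$$\operatorname{dist}(\bar x,y)=k-\operatorname{dist}(x,y).$$

**Lemma 5.** *Let $k\in\{4,6\}$, let $G$ be a planar graph, and let $d:E(G)\to\{1,\dots,k-1\}$. Suppose that every cycle $C$ of $G$ satisfies*

1. *$\sum_{e\in C}d(e)$ is even;*
2. *$\sum_{e\in C}\min\{d(e),\,k-d(e)\}\ge k$.*

*Then there is a map $f:V(G)\to\mathbb F_2^k$ such that $\operatorname{dist}(f(u),f(v))=d(uv)$ for every edge $uv$.*

The proof uses the correspondence between $T$-join packings and homomorphisms to projective cubes, developed by Naserasr [12], Guenin, and Naserasr, Rollová and Sopena [13]. Related uses of short negative cycles to control distances appear in [3, 14].

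*Proof.* We may assume that $G$ is connected and has an edge. Fix a plane embedding. Replace each edge $e=uv$ by two internally disjoint $u$–$v$ paths drawn alongside it: a path $P_e$ of length $d(e)$ and a path $Q_e$ of length $k-d(e)$. The resulting plane graph $B$ is simple, connected and bridgeless. Let $\Sigma$ consist of exactly one edge from each path $Q_e$.

*Every cycle of $B$ has even length at least $k$.* The cycles $P_e\cup Q_e$ have length $k$. Any other cycle arises from a cycle $C$ of $G$ by choosing one of $P_e,Q_e$ for each $e\in C$. Since $k$ is even, its length is even by condition 1. Its length is at least $k$ by condition 2.

Let $B^*$ be the plane dual of $B$, and identify its edges with those of $B$. Let $T$ be the set of vertices of $B^*$ incident with an odd number of edges of $\Sigma$. Then $|T|$ is even and $\Sigma$ is a $T$-join.

A $T$-cut of $B^*$ contains an odd number of edges of $\Sigma$, so it is nonempty. By duality it is a disjoint union of edge sets of cycles of $B$. Its size is therefore even and at least $k$. Theorem A gives pairwise disjoint $T$-joins $J_1,\dots,J_k$.

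The set $J_i\mathbin{\triangle}\Sigma$ has even degree at every vertex of $B^*$. By duality it is an edge cut of $B$. Thus there are sets $U_i\subseteq V(B)$ with
$$J_i=\Sigma\mathbin{\triangle}\delta(U_i)\qquad(1\le i\le k).$$
For $v\in V(G)$, let the $i$th coordinate of $f(v)$ be 1 if $v\in U_i$, and 0 otherwise.

Fix an edge $e=uv$ of $G$. The cycle $P_e\cup Q_e$ meets $\Sigma$ in one edge, and it meets every edge cut in an even number of edges. So it meets each $J_i$ in an odd number of edges. The cycle has $k$ edges and the $k$ sets $J_i$ are disjoint. Hence each $J_i$ contains exactly one of its edges, and each of its edges lies in exactly one $J_i$.

Since $P_e$ has no edge in $\Sigma$,
$$E(P_e)\cap\delta(U_i)=E(P_e)\cap J_i .$$
This set has one element for exactly $d(e)$ indices $i$, and is empty for the others. So exactly $d(e)$ of the sets $U_i$ separate $u$ from $v$. That is, $\operatorname{dist}(f(u),f(v))=d(e)$. ∎

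Adding a fixed word to all the labels in one component of $G$ preserves the conclusion of the lemma.

## 4. Two-edge-coloured planar graphs

Define a 2-edge-coloured graph $R$ as follows. Its vertices are the 32 even words of $\mathbb F_2^6$. Two words are joined by a red edge if they are at distance 2, and by a blue edge if they are at distance 4.

**Proof of Theorem 2.** Let $G$ be a planar graph with red and blue edges. Put $d(e)=2$ on red edges and $d(e)=4$ on blue edges, and take $k=6$.

Condition 1 of Lemma 5 holds because every $d(e)$ is even. Condition 2 holds because $\min\{d(e),6-d(e)\}=2$ for every edge and every cycle has at least three edges.

Let $f$ be the map given by the lemma. Adjacent vertices receive words of the same parity. After translating the labels in each component, we may assume that all labels are even. Then $f$ is a homomorphism from $G$ to $R$. ∎

## 5. Oriented planar graphs

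### 5.1 The target

Define the *class* of a word $x=(x_1,x_2,x_3,x_4)\in\mathbb F_2^4$ to be
$$c(x)=(x_1+x_2,\;x_1+x_3)\in\mathbb F_2^2 .$$
The map $c$ is linear, with kernel $\{0000,0001,1110,1111\}$. This gives three facts:

- each of the four classes contains four words;
- $c(\bar x)=c(x)$;
- words at distance 2 have different classes.

Fix a linear order $<$ on the four classes. Put $Z_0=\mathbb F_2$ for the zero class, and $Z_a=\mathbb F_2^2$ for each of the three classes $a\ne0$. For distinct classes $a,b$, define $\lambda_{a,b}:Z_a\to\mathbb F_2$ by
$$\lambda_{a,b}(z)=\begin{cases} z&\text{if }a=0,\\ z\cdot(a+b)&\text{if }a\ne0,\end{cases}$$
where the dot denotes the standard inner product on $\mathbb F_2^2$. These maps have two properties.

**(L1)** Each $\lambda_{a,b}$ is onto.

**(L2)** If $a,b,b'$ are distinct and $a\ne0$, then $z\mapsto(\lambda_{a,b}(z),\lambda_{a,b'}(z))$ maps $Z_a$ onto $\mathbb F_2^2$.

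Property (L1) holds because $a+b\neq0$. For (L2), the vectors $a+b$ and $a+b'$ are distinct and nonzero, so they form a basis of $\mathbb F_2^2$.

Let $H$ have vertex set
$$V(H)=\{(x,z):x\in\mathbb F_2^4,\ z\in Z_{c(x)}\}.$$
It has $4\cdot2+12\cdot4=56$ vertices. The arc between $(x,z)$ and $(y,w)$ is determined by the following rules.

**(H1)** Suppose $\operatorname{dist}(x,y)$ is odd. Name the two vertices so that $x$ is even and $y$ is odd. The arc goes from $(x,z)$ to $(y,w)$ if the distance is 1, and in the opposite direction if the distance is 3.

**(H2)** Suppose $\operatorname{dist}(x,y)=2$. Name the two vertices so that $a=c(x)<b=c(y)$. The arc goes from $(x,z)$ to $(y,w)$ if
$$x_1+y_1+\lambda_{a,b}(z)+\lambda_{b,a}(w)=0,$$
and in the opposite direction otherwise.

**(H3)** If $\operatorname{dist}(x,y)\in\{0,4\}$, there is no arc.

There are no loops, and each pair of vertices receives at most one arc. So $H$ is an oriented graph. The term $x_1+y_1$ in (H2) is needed only for Corollary 4.

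### 5.2 Equations on a triangle-forest

The next lemma extends the usual procedure of choosing one bit per vertex along a forest, as in [1, 19].

**Lemma 6.** *Let $F$ be a triangle-forest with a proper vertex colouring $a:V(F)\to\mathbb F_2^2$. For every $\varepsilon:E(F)\to\mathbb F_2$, one can choose $z_v\in Z_{a(v)}$ for all $v\in V(F)$ so that*
$$\lambda_{a(u),a(v)}(z_u)+\lambda_{a(v),a(u)}(z_v)=\varepsilon(uv)\qquad\text{for all }uv\in E(F).\tag{1}$$

*Proof.* Each component of $F$ can be built from a single vertex by adding its blocks one at a time, so that each new block meets the part already built in exactly one vertex. Choose the value at the first vertex arbitrarily. Now consider a new block, and let $r$ be its vertex whose value has already been chosen.

If the block is an edge $rv$, use (L1) to choose $z_v$ satisfying (1) on $rv$.

If the block is a triangle $rvw$, then $a(r),a(v),a(w)$ are distinct. In particular, at least one of $a(v),a(w)$ is nonzero, say $a(w)\ne0$. First use (L1) to choose $z_v$ satisfying (1) on $rv$. The equations on $rw$ and $vw$ now prescribe the two values
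$$\lambda_{a(w),a(r)}(z_w)\quad\text{and}\quad\lambda_{a(w),a(v)}(z_w).$$
By (L2), some $z_w$ gives both. ∎

### 5.3 Proof of Theorem 1

Let $G$ be an oriented planar graph. Edges, cycles and components refer to its underlying graph. By Theorem B, there is a partition $V(G)=X\cup Y$ such that $G[X]$ and $G[Y]$ are triangle-forests. Call an edge *crossing* if it joins $X$ to $Y$, and *internal* otherwise.

**Step 1: choosing the words.** Define
$$d(e)=\begin{cases}
1&\text{if $e$ is directed from $X$ to $Y$},\\
3&\text{if $e$ is directed from $Y$ to $X$},\\
2&\text{if $e$ is internal.}
\end{cases}$$

We check the conditions of Lemma 5 for $k=4$. Suppose a cycle has $s$ crossing edges and $t$ internal edges. Then $s$ is even, which gives condition 1. The sum in condition 2 equals $s+2t$. This number is even and is at least $s+t\ge3$, so it is at least 4.

The lemma gives $f:V(G)\to\mathbb F_2^4$ with $\operatorname{dist}(f(u),f(v))=d(uv)$ on every edge. The parity of the label changes exactly along the crossing edges. After translating the labels in each component, we may assume that the vertices of $X$ have even words and the vertices of $Y$ have odd words.

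**Step 2: choosing the extra bits.** Let $F$ be the spanning subgraph formed by the internal edges. It is the disjoint union of $G[X]$ and $G[Y]$, so it is a triangle-forest. Put $a(v)=c(f(v))$. The ends of an internal edge have words at distance 2, so $a$ is a proper colouring of $F$.

For an internal edge $uv$ with $a(u)<a(v)$, put
$$\varepsilon(uv)=\begin{cases}
f(u)_1+f(v)_1&\text{if the arc goes from $u$ to $v$},\\
f(u)_1+f(v)_1+1&\text{if the arc goes from $v$ to $u$}.
\end{cases}$$
Let $(z_v)$ be the solution of (1) given by Lemma 6, and define
$$h(v)=(f(v),z_v)\in V(H).$$

**Step 3: checking the arcs.** Let $uv$ be a crossing edge with $u\in X$ and $v\in Y$. Then $f(u)$ is even and $f(v)$ is odd. Their distance is 1 if the arc goes from $u$ to $v$, and 3 otherwise. By (H1), the map $h$ preserves this arc.

Let $uv$ be an internal edge with $a(u)<a(v)$. Then (H2) applies to $h(u)$ and $h(v)$. By (1), the sum in that rule equals
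$$f(u)_1+f(v)_1+\varepsilon(uv).$$
This is zero exactly when the arc of $G$ goes from $u$ to $v$. So $h$ preserves this arc too.

Therefore $h$ is a homomorphism from $G$ to $H$. ∎

## 6. The remaining results

**Proof of Theorem 3.** Define $H'$ by the rules (H1)–(H3), but take $Z_a=\mathbb F_2$ and $\lambda_{a,b}(z)=z$ for every class $a$. Then $H'$ has $16\cdot2=32$ vertices, and (L1) still holds.

Property (L2) was used only for triangular blocks in Lemma 6. So if $G[X]$ and $G[Y]$ are forests, the proof of Theorem 1 gives a homomorphism from $G$ to $H'$.

It remains to see that the two named classes have such partitions. Every nonempty triangle-free planar graph has a vertex of degree at most three. Delete this vertex, partition the rest into two induced forests by induction, and put the vertex into a part containing at most one of its neighbours. For 2-outerplanar graphs, the existence of a partition into two induced forests is a theorem of Borradaile, Le and Sherman-Bennett [5]. ∎

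**Proof of Corollary 4.** In $R$, the vertices $x$ and $\bar x$ have the same neighbours, joined to them by opposite colours. Given a homomorphism to $R$, switch every vertex whose image $x$ has $x_1=1$, and replace its image by $\bar x$. The result is a homomorphism of the switched graph that uses only the 16 vertices of $R$ with $x_1=0$.

In $H$, the vertices $(x,z)$ and $(\bar x,z)$ have the same neighbours, joined to them in opposite directions. To see this, note that complementing $x$ preserves its parity and its class. In (H1) it exchanges the distances 1 and 3. In (H2) it preserves the distance 2 and changes only the term $x_1$ of the sum.

Given a homomorphism to $H$, push every vertex whose image $(x,z)$ has $x_1=1$, and replace its image by $(\bar x,z)$. The result is a homomorphism of the pushed graph that uses only the 28 vertices of $H$ with $x_1=0$. ∎

## 7. What remains open

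We do not determine the exact values. The bounds are now
$$18\le\chi_{1,0}(\mathcal P)\le56,\qquad 20\le\chi_{0,2}(\mathcal P)\le32 .$$

The difference between our two upper bounds comes from the triangles allowed by Theorem B. One possible route to a smaller oriented bound is a different partition. Suppose that $G[Y]$ is a forest and $G[X]$ is chordal with no $K_4$. Use one extra bit over each odd word, and two extra bits with $\lambda_{a,b}(z)=z\cdot(a+b)$ over each even word. The vertices of $X$ can be ordered so that the earlier neighbours of each one form a clique of size at most two, so (1) can again be solved greedily. The target then has 48 vertices. We do not know whether such a partition always exists; this is a strengthening of a question in [10].

Finally, a 4-edge-colouring is a pair of 2-edge-colourings. Taking a product of two copies of $R$ therefore gives $\chi_{0,4}(\mathcal P)\le32^2=1024$, compared with $5\cdot4^4=1280$. Our method does not improve the bound 405 for $2n+m=3$.
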